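\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rational points are computable on almost all genus two curves with rational Weierstrass points}
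\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that finds all rational points on a genus two curve over $\Q$ with six rational Weierstrass points, provided that none of three explicit cross-ratios has a power of $2$ as its numerator. This condition holds for $100\%$ of such curves. The algorithm also applies to a class of hyperelliptic curves of arbitrary genus that need not have any rational Weierstrass point. We make no assumption on Mordell--Weil ranks and use no unproved conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A curve of genus at least $2$ over a number field has finitely many rational points, by Faltings \cite{Fal}. The \textsf{effective Mordell problem} asks for an algorithm that finds them. The methods of Chabauty and of Manin--Demjanenko, and their refinements, require the Mordell--Weil rank to be small; see for instance \cite{Col,CVV}. Here we solve the problem, whatever the rank, for a large class of hyperelliptic curves over $\Q$.

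A real binary quadratic form $Q$ of positive discriminant determines a closed arc $I(Q)=\{Q\le 0\}$ in the circle $\PP^1(\R)$. For coprime binary quadratic forms we put
\[
 \nu(Q,Q')=\frac{\disc Q\cdot\disc Q'}{\Res(Q,Q')}\,.
\]

\begin{Theorem}\label{main}
Let $C$ be the curve $y^2=f$, where $f$ is a separable integral binary form of even degree. Suppose that $f$ is divisible by $Q_1Q_2Q_3$, where the $Q_i$ are integral quadratic forms of positive discriminant such that
\begin{enumerate}
\item the three arcs $I(Q_i)$ are pairwise disjoint, and $f\le 0$ on each of them;
\item for $i\ne j$, the numerator of $\nu(Q_i,Q_j)$ has an odd prime factor.
\end{enumerate}
There is an algorithm which, given these data, computes $C(\Q)$.
\end{Theorem}

For example, the theorem applies for every integer $d>0$ to
\[
 y^2=d\,(t^2-3)(t^2-8t+13)(t^2-22t+118)\,,
\]
where the prime $3$ serves in (2). For genus two curves with rational Weierstrass points, condition (1) can always be arranged. Write
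\[
 [a,b;c,d]=\frac{(b-a)(d-c)}{(c-a)(d-b)}\,.
\]

\begin{Corollary}\label{genus2}
Let $C\colon y^2=f$ be a genus two curve over $\Q$ such that $f$ has six roots $a_1,\dots,a_6\in\PP^1(\Q)$. Number them in cyclic order so that $f$ is negative on the arcs $(a_1,a_2)$, $(a_3,a_4)$, $(a_5,a_6)$. If none of
\[
 [a_1,a_2;a_3,a_4]\,,\qquad [a_3,a_4;a_5,a_6]\,,\qquad [a_5,a_6;a_1,a_2]
\]
has numerator in $\{1,2,4,8,\dots\}$, then $C(\Q)$ is computable.

When the curves are ordered by the size of the coefficients of six integral linear factors of $f$, this hypothesis holds with density $1$. Likewise, condition \textup{(2)} of Theorem~\ref{main} holds with density $1$ among the triples $(Q_1,Q_2,Q_3)$ with disjoint arcs.
\end{Corollary}

These results fall short of the effective Mordell problem in genus two. They say nothing about irreducible sextics, and they miss some split ones, such as $(t-1)(t-2)\cdots(t-6)$. The algorithm is also far from practical.

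The closest earlier work is that of Alp\"oge \cite{Alp}. He bounded effectively the heights of abelian varieties of $\GL_2$-type with given bad primes over a totally real field of odd degree; over $\Q$ this is due to von K\"anel \cite{vK}. From this he deduced effective Mordell for complete curves over such fields that map nontrivially to a Hilbert modular variety. To reach other curves one can use the theorem of Bogomolov and Tschinkel \cite{BT} that every hyperelliptic curve of genus at least $2$ has an \'etale cover dominating a fixed curve. The idea of combining that theorem with modularity is, to our knowledge, also Alp\"oge's \cite{Thesis}. It gives only a conditional result, because rational points lift to these covers over fields with complex places, where the required modularity statements are not known. Our contribution is a correspondence of this kind along which rational points lift over \emph{totally real} fields, and whose target carries abelian surfaces with a place of multiplicative reduction.

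For arbitrary curves, effective Mordell follows from an effective $abc$ conjecture \cite{Elk}. It also follows from the Hodge, Tate and Fontaine--Mazur conjectures \cite{AL}. The introduction of \cite{Voj} mentions recently announced general proofs of Vojta's conjecture. We have not seen them and do not know whether they are effective; nothing here depends on them.

Theorem~\ref{main} is a consequence of the following statement about a single arc. If $I(Q_1)$ and $I(Q_2)$ are disjoint, we call the two components of the complement of their union the \textsf{gaps}.

\begin{Theorem}\label{gap}
Let $f$ be a separable integral binary form of even degree, divisible by $Q_1Q_2$, where the $Q_i$ are integral quadratic forms of positive discriminant with disjoint arcs. Suppose that the numerator of $\nu(Q_1,Q_2)$ has an odd prime factor, and that $f$ has a root $\theta$ all of whose conjugates are real and lie in one gap. Then one can compute all rational points of $y^2=f$ that lie over the other gap.
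\end{Theorem}

We prove this by attaching to each such point an abelian surface of the kind treated in the next theorem. The fields that occur will usually have even degree.

\begin{Theorem}\label{shaf}
Let $F$ be a totally real number field, $S$ a finite set of primes of $F$, and $\pp\in S$. One can compute an upper bound for the stable Faltings heights of the abelian surfaces $A/F$ such that $\Z[\sqrt2]$ embeds in $\End_F A$, the reduction of $A$ is good outside $S$, and the reduction at $\pp$ is not potentially good.
\end{Theorem}

Theorem~\ref{shaf} is a variant of Alp\"oge's bound in which the prime $\pp$ replaces the parity hypothesis. We prove it by a search of the kind used by Alp\"oge and Lawrence \cite{AL}. The termination of the search rests on potential modularity, much as modularity is applied to descent obstructions in \cite{HV,PVZ}. The proofs of all the results above are completed in Section~\ref{proofs}.

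\section{Pairs and triples of quadratic forms}\label{forms}

We usually write binary forms in an affine variable $Z$. For $G=\alpha Z^2+\beta Z+\gamma$ and $\tilde G=\tilde\alpha Z^2+\tilde\beta Z+\tilde\gamma$ put
\[
 \langle G,\tilde G\rangle=\beta\tilde\beta-2\alpha\tilde\gamma-2\tilde\alpha\gamma\,.
\]
Then $\disc G=\langle G,G\rangle$ and
\begin{equation}\label{res}
 4\Res(G,\tilde G)=\langle G,\tilde G\rangle^2-\disc G\,\disc\tilde G\,.
\end{equation}
If $G$ has roots $z_1,z_2$ and $\tilde G$ has roots $z_3,z_4$, then
\begin{equation}\label{cross}
 \nu(G,\tilde G)=\lambda^2/(1-\lambda)\,,\qquad \lambda=[z_1,z_2;z_3,z_4]\,.
\end{equation}

By a \textsf{valuation} we mean a valuation $v$ on $\Qbar$ over a prime $p$, with $v(p)=1$. Suppose $p$ is odd. The points of $\PP^1(\Qbar)$ are ends of the metric tree of $v$-adic discs, and the two roots of a separable quadratic form are joined by a geodesic. By \eqref{cross},
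\begin{equation}\label{dist}
 v(\nu(G,\tilde G))=
 \begin{cases}
 -d&\text{if the two geodesics overlap in a segment of length $d>0$,}\\
 2d&\text{otherwise, where $d\ge0$ is the distance between them.}
 \end{cases}
\end{equation}

The roots of a separable sextic $g$ span a subtree. Each of its bounded edges separates the roots as $2|4$ or as $3|3$, and at most one edge is of type $3|3$. We use two standard facts about the Jacobian $J$ of $y^2=g$; see \cite{DDMM}.
\begin{enumerate}
\item[(R1)] If there is an edge of type $2|4$, then $J$ does not have potentially good reduction. (Such an edge lifts to a loop in the dual graph of the stable reduction.)
\item[(R2)] Suppose that $g$ and its roots are defined over the maximal unramified extension of $\Q_p$. Suppose also that there is no bounded edge, or that there is only one, of type $3|3$ and of even length. Then a quadratic twist of $J$ has good reduction. (In the second case a twist of the curve reduces to two elliptic curves meeting in a point.)
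\end{enumerate}

A \textsf{frame} is a triple $G_i=\alpha_iZ^2+\beta_iZ+\gamma_i$ over $\Qbar$ whose coefficient vectors $\alpha,\beta,\gamma\in\Qbar^3$ satisfy
\[
 \beta\cdot\beta=1\,,\qquad \alpha\cdot\gamma=\tfrac12\,,\qquad
 \alpha\cdot\alpha=\gamma\cdot\gamma=\alpha\cdot\beta=\beta\cdot\gamma=0\,.
\]
These relations imply that $\beta\beta^{T}+2\alpha\gamma^{T}+2\gamma\alpha^{T}$ is the identity matrix. Put
\[
 B_i=\beta_i^2\,,\qquad D_i=1-2B_i\,,
\]
so that $\sum B_i=\sum D_i=1$. For $\{i,j,k\}=\{1,2,3\}$ the matrix identity and \eqref{res} give
\begin{equation}\label{gram}
 \disc G_i=-D_i\,,\qquad \langle G_i,G_j\rangle=2\beta_i\beta_j\,,\qquad 4\Res(G_i,G_j)=D_k\,.
\end{equation}
We only consider frames with $D_1D_2D_3\ne0$. Then $y^2=G_1G_2G_3$ is a curve of genus two, and
\begin{equation}\label{nuD}
 \nu(G_i,G_j)=4D_iD_j/D_k\,.
\end{equation}

\section{Four lemmas}

The first lemma is a form of Humbert's description of real multiplication by $\sqrt2$. The correspondence in its proof is Richelot's; see \cite{BM,Ben}.

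\begin{Lemma}\label{RM}
Let $F$ be a number field containing $\sqrt2$, and let $g\in F[Z]$ be a nonzero constant multiple of $G_1G_2G_3$ for some frame. Then $\Z[\sqrt2]$ embeds in the ring of $F$-endomorphisms of the Jacobian of $y^2=g$.
\end{Lemma}

\begin{proof}
It is enough to find an endomorphism over $\Qbar$ that acts on the differentials $dZ/y$ and $Z\,dZ/y$ by $\sqrt2$ and $-\sqrt2$. An endomorphism is determined by its action on differentials, so this one will have square $2$ and will be defined over $F$. We may therefore take $g=G_1G_2G_3$.

Put $\epsilon=2\det(\alpha,\beta,\gamma)$. The frame relations give $\epsilon^2=-1$ and
\[
 \alpha\times\beta=\epsilon\alpha\,,\qquad 2\alpha\times\gamma=-\epsilon\beta\,,\qquad \beta\times\gamma=\epsilon\gamma\,.
\]
Hence
\begin{equation}\label{ids}
 G_1'G_2-G_1G_2'=\epsilon\, G_3(-Z)\,,\qquad \sum_iG_i(Z)G_i(T)=\tfrac12(Z+T)^2\,.
\end{equation}
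Let $\Phi(Z,T)=G_1(Z)G_1(T)+G_2(Z)G_2(T)$. By the second identity, the equations
\[
 \Phi(Z,T)=0\,,\qquad \sqrt{-2}\;yw=G_1(Z)G_1(T)(Z+T)
\]
define a correspondence that sends a general point $(Z,y)$ of the curve to two points $(T,w)$ of the curve. By the first identity, $\Phi_Z=\epsilon\, G_1(T)G_3(-Z)/G_2(Z)$ on this correspondence. Since $dT=-(\Phi_Z/\Phi_T)\,dZ$, for a polynomial $P$ of degree at most $1$ we obtain
\[
 \frac{P(T)\,dT}{w}=-\epsilon\sqrt{-2}\;G_3(Z)G_3(-Z)\,\frac{P(T)}{(Z+T)\Phi_T}\,\frac{dZ}{y}\,.
\]
By the residue theorem, the sum of $P(T)/((Z+T)\Phi_T)$ over the two values of $T$ is $-P(-Z)/\Phi(Z,-Z)$. Also $\Phi(Z,-Z)=-G_3(Z)G_3(-Z)$ by \eqref{ids}. The correspondence therefore sends $P(Z)\,dZ/y$ to $-\epsilon\sqrt{-2}\,P(-Z)\,dZ/y$. As $(\epsilon\sqrt{-2})^2=2$, it or its negative is the required endomorphism.
\end{proof}

\begin{Lemma}\label{tree}
Fix a frame and a valuation $v$ over an odd prime, and consider the tree spanned by the roots of $G_1G_2G_3$.
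\begin{enumerate}
\item If every $v(D_i)$ is $0$, there is no bounded edge.
\item If the $v(D_i)$ are $0,m,m$ in some order, or $-m,-m,-m$, with $m>0$, then there is exactly one bounded edge. It has type $3|3$ and length $m$.
\item If the maximum of the $v(D_i)$ is attained only once, there is an edge of type $2|4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $g_i$ be the geodesic of $G_i$. We use \eqref{dist} and \eqref{nuD}, and the fact that three pairwise intersecting geodesics in a tree have a common point.

In case (1), any two of the $g_i$ meet in exactly one point. So the six ends leave the common point in six different directions.

Suppose the valuations are $0,m,m$ in this order. Then $g_2$ and $g_3$ each meet $g_1$ in one point, and they are at distance $m$ from each other. This gives the tree in (2).

Suppose they are all $-m$, so that any two of the $g_i$ overlap in a segment of length $m$. Assume first that $g_1\cap g_2\cap g_3$ has positive length. At each of its two ends at most one pair of geodesics continues together. Some pair therefore continues at neither end, so the length is $m$. Then no pair continues, and we have the tree in (2).

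Otherwise the triple intersection is a point. In a coordinate centred there, suitable multiples of the $G_i$ reduce to $Z$, $Z(Z-1)$ and $Z-1$. The quantity
\[
 \frac{\langle G_1,G_2\rangle\langle G_2,G_3\rangle\langle G_3,G_1\rangle}{\disc G_1\,\disc G_2\,\disc G_3}
\]
is unchanged by scaling the forms or changing the coordinate, so it reduces to $-1$. By \eqref{gram} it equals $\prod_i 2B_i/(2B_i-1)$, which reduces to $1$ because $v(B_i)=-m$. This is a contradiction.

For (3), suppose there is no edge of type $2|4$. If there is no bounded edge, then \eqref{dist} and \eqref{nuD} give $v(D_i)=0$ for all $i$. Otherwise there is one bounded edge, of length $m$ say, and it is traversed by all three geodesics or by exactly one. The same formulas then give the valuations $-m,-m,-m$ or $0,m,m$. In every case the maximum is attained at least twice.
\end{proof}

The next lemma produces abelian surfaces from points of a line with four marked points $0,\infty,1,W_0$.

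\begin{Lemma}\label{surface}
Let $F_0$ be a totally real number field, and let $S$ be a finite set of rational primes containing $2$ and the primes ramified in $F_0$. Suppose that $W,W_0\in F_0$ satisfy the following conditions.
\begin{enumerate}
\item[(a)] At every real embedding, $W_0>0$ and $W$ lies strictly between $1$ and $W_0$.
\item[(b)] For every valuation $v$ over a prime outside $S$,
\[
 v(W_0)=v(1-W_0)=0\,,\qquad v(W)\in4\Z\,,\qquad v(W-1),\ v(W-W_0)\in2\Z\,.
\]
\item[(c)] For some valuation $v_0$ over an odd prime, $v_0(W)>0$ and $v_0(W_0)>0$.
\end{enumerate}
Then there are a totally real extension $F/F_0$ of degree at most $16$, unramified outside $S$, and a genus two curve $H\colon y^2=g$ over $F$ whose Jacobian $J$ has these properties.
\begin{enumerate}
\item $\Z[\sqrt2]$ embeds in $\End_FJ$.
\item At each prime outside $S$, some quadratic twist of $J$ has good reduction.
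\item $J$ does not have potentially good reduction at $v_0$.
\item $16W=\nu(G_1,G_3)\,\nu(G_2,G_3)$ for some factorization of $g$ into quadratics $G_i$ over $\Qbar$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $h,e\in\Qbar$ with
\[
 h^2=W\,,\qquad e^2=\frac{W-W_0}{1-W_0}\,.
\]
Since $(h+e)+(h-e)=2h$, we can choose the sign of $e$ so that $v_0(h+e)\le v_0(h)$. We have
\begin{equation}\label{he}
 1-h^2=(1-W_0)(1-e^2)\,,\qquad h^2-e^2=W_0(1-e^2)\,.
\end{equation}
By (a), all conjugates of $h$ and $e$ are real, with $0<|e|<1$, $|e|<|h|$ and $|h|\ne1$. Thus
\[
 \Delta=h(1-e)(h-e)
\]
is totally positive, and $F=F_0(\sqrt2,h,e,\sqrt\Delta)$ is totally real.

Let $v$ lie over a prime outside $S$. By (b), the numbers $v(h)$, $v(e^2)$ and $v(1-h^2)$ are even integers. By \eqref{he} there are three possibilities.
\begin{itemize}
\item $v(h)\ge0$ and $v(1-h^2)=0$. Then $1\pm h$, $1\pm e$ and $h\pm e$ are all units.
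\item $v(1-h^2)=m>0$. Then each of $h$ and $e$ is congruent to $1$ or $-1$. In each of the three pairs $1\pm h$, $1\pm e$, $h\pm e$, one member is a unit and the other has valuation $m$.
\item $v(h)=-m<0$. Then all six of these elements have valuation $-m$.
\end{itemize}
In particular $v(\Delta)$ is even. So $F$ is unramified outside $S$.

Define $D_1,D_2,D_3$ by
\begin{equation}\label{Ds}
 D_3=-h\,,\qquad D_1+D_2=1+h\,,\qquad D_1D_2=\frac{h(1+h)(1+e)}{2(h+e)}\,,
\end{equation}
and put $B_i=(1-D_i)/2$. Then $\sum B_i=1$, and direct calculation gives
\begin{equation}\label{Bs}
 \begin{gathered}
 B_3=\frac{1+h}2\,,\qquad B_1+B_2=\frac{1-h}2\,,\qquad B_1B_2=\frac{h(1-h)(1-e)}{8(h+e)}\,,\\
 (D_1-D_2)^2=\frac{(h^2-1)(h-e)}{h+e}\,.
 \end{gathered}
\end{equation}
All the $B_i$ and $D_i$ are nonzero, $D_1\ne D_2$, and
\begin{equation}\label{square}
 -B_1B_2B_3\,(D_1-D_2)^2=\Delta\left(\frac{1-h^2}{4(h+e)}\right)^2.
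\end{equation}

Let $L$ be the cubic \'etale $F$-algebra $F[T]/((T-D_1)(T-D_2))\times F$. Let $B\in L$ be the element whose three images in $\Qbar$ are $B_1,B_2,B_3$. The quadratic form $x\mapsto\Tr(Bx^2)$ on $L$ takes the value $1$ at $x=1$. Modulo squares its determinant is $B_1B_2B_3(D_1-D_2)^2$, which is $-1$ by \eqref{square}. The orthogonal complement of $1$ is therefore a hyperbolic plane. Choose isotropic vectors $a,c$ in it with $\Tr(Bac)=1/2$, and put
\[
 g=N_{L/F}(aZ^2+Z+c)\,.
\]
If $a_i,c_i$ are the images of $a,c$ in $\Qbar$, then the forms $G_i=\sqrt{B_i}\,(a_iZ^2+Z+c_i)$ are a frame with invariants $B_i$ and $D_i$. Now (1) follows from Lemma~\ref{RM}. Property (4) follows from \eqref{nuD}, since $D_3^2=W$.

For (2), let $v$ lie over a prime outside $S$. The three possibilities above, together with \eqref{Ds} and \eqref{Bs}, give the following valuations, up to interchanging the indices $1$ and $2$. In each row $m$ is a positive even integer.
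\[
\begin{array}{l|c|c}
 &v(D_1),\,v(D_2),\,v(D_3)&v(B_1),\,v(B_2),\,v(B_3)\\ \hline
 v(h)=v(1-h^2)=0&0,0,0&0,0,0\\
 v(h)=m&0,m,m&m,0,0\\
 h\equiv1,\ e\equiv1&0,0,0&m,m,0\\
 h\equiv1,\ e\equiv-1&0,0,0&0,0,0\\
 h\equiv-1,\ e\equiv1&0,0,0&0,0,m\\
 h\equiv-1,\ e\equiv-1&m,m,0&0,0,m\\
 v(h)=-m&-m,-m,-m&-m,-m,-m
\end{array}
\]
Since $v((D_1-D_2)^2)$ is even, $L$ splits over the maximal unramified extension of the completion. The discriminant of $a_iZ^2+Z+c_i$ is $-D_i/B_i$, which has even valuation. So the roots of $g$ also lie in that extension. Lemma~\ref{tree} and (R2) now give (2).

Finally, (c) gives $v_0(h)>0$ and $v_0(e)>0$, so $0<v_0(h+e)\le v_0(h)$. By \eqref{Ds}, $D_1+D_2$ is a unit at $v_0$ and
\[
 0\le v_0(D_1D_2)<v_0(h)=v_0(D_3)\,.
\]
Thus $v_0(D_3)$ exceeds both $v_0(D_1)$ and $v_0(D_2)$. Property (3) follows from Lemma~\ref{tree} and (R1).
\end{proof}

The last lemma produces $W$ from a rational point. Represent $\theta$ by a vector with coordinates in the ring of integers of $\Q(\theta)$. Represent points $t\in\PP^1(\Q)$ by primitive integer vectors, and write $[t,\theta]$ for the determinant of the two vectors. Put
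\[
 U=Q_1(t)Q_2(\theta)\,,\qquad V=Q_2(t)Q_1(\theta)\,.
\]

\begin{Lemma}\label{lift}
Under the hypotheses of Theorem~\ref{gap}, one can compute a finite set $S$ of primes with the following property. Let $t\in\PP^1(\Q)$ lie in the gap not containing $\theta$, with $f(t)$ a nonzero square and $U\ne V$. Then there are a totally real field $F_0$ of degree at most $32\deg f$ and elements $W,W_0\in F_0$ that satisfy the hypotheses of Lemma~\ref{surface}, with $v_0$ over a prime of $S$. Moreover, from the value of $W$ one can compute a finite set containing $t$.
\end{Lemma}

\begin{proof}
Put $j=-\langle Q_1,Q_2\rangle$, and choose $\delta_1,\delta_2,\rho$ with
\[
 4\delta_i^2=\disc Q_i\,,\qquad \rho^2=\Res(Q_1,Q_2)\,.
\]
Then $j^2-4\rho^2=16\delta_1^2\delta_2^2$ by \eqref{res}. Let $P_i$ be the value at $(t,\theta)$ of the symmetric bilinear form attached to $Q_i$, and choose $s_i$ with $s_i^2=Q_i(t)Q_i(\theta)$. We have the identities
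\begin{equation}\label{polar}
 P_i^2-s_i^2=\delta_i^2[t,\theta]^2\,,\qquad 2P_1P_2=U+V-\tfrac j2[t,\theta]^2\,.
\end{equation}
The second is bilinear in $(Q_1,Q_2)$, and is immediate when both forms are squares of linear forms. Let $F_0=\Q(\theta,\delta_1,\delta_2,\rho,s_1,s_2)$, and define
\[
 \lambda_i=\frac{P_i+s_i}{\delta_i[t,\theta]}\,,\qquad k=\frac{j+2\rho}{4\delta_1\delta_2}\,,\qquad
 W=-k\lambda_1\lambda_2\,,\qquad W_0=k^2=\frac{j+2\rho}{j-2\rho}\,.
\]
Changing the sign of $s_i$ inverts $\lambda_i$. Put
\[
 X=\frac{U+V+2s_1s_2}{[t,\theta]^2}=\frac{(U+s_1s_2)^2}{U[t,\theta]^2}\,.
\]
This is nonzero because $U\ne V$. From \eqref{polar} we get
\[
 \lambda_1\lambda_2+(\lambda_1\lambda_2)^{-1}=\frac{X-j/2}{\delta_1\delta_2}\,,
\]
and we also have $k+k^{-1}=j/(2\delta_1\delta_2)$. Therefore
\begin{equation}\label{key}
 (W-1)(W-W_0)=-\frac{4WX}{j-2\rho}\,.
\end{equation}

We first check (a). Fix a complex embedding of $F_0$; the image of $\theta$ is real. After a real linear change of variables and positive scalings we may assume that
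\[
 Q_1=Z^2-m^2\,,\qquad Q_2=n^2-Z^2\,,\qquad 0<m<n\,.
\]
These operations do not affect the signs we need. Now $j=2(m^2+n^2)$ and $\rho=\pm(n^2-m^2)$, so $j\pm2\rho>0$ and $W_0>0$. The gaps are the two components of $m<|Z|<n$, and both $Q_i$ are positive there. So the $s_i$ are real, and $F_0$ is totally real. Since $t$ and $\theta$ lie in different gaps we have $t\theta<0$, and hence
\[
 P_1=t\theta-m^2<0<n^2-t\theta=P_2\,.
\]
As $|s_i|<|P_i|$ by \eqref{polar}, it follows that $W>0$. Also $X>0$, so \eqref{key} shows that $W$ lies strictly between $1$ and $W_0$.

Let $p$ be an odd prime dividing the numerator of $\nu(Q_1,Q_2)$. Let $S$ contain $2$, $p$, the primes ramified in $\Q(\theta)$, and the primes dividing $\disc f$. Enlarge it so that $\delta_1,\delta_2,\rho,Q_1(\theta),Q_2(\theta)$ are units outside $S$. This choice does not depend on $t$.

To check (b), let $v$ lie over a prime outside $S$. Then $j\pm2\rho$, $k$, $W_0$ and $1-W_0$ are units. At most one root of $f$ is congruent to $t$. So each of $v(Q_1(t))$, $v(Q_2(t))$ and $v([t,\theta])$ equals $0$ or $v(f(t))$, and is therefore even. Consequently $F_0$ is unramified at $v$, and $v(X)$ is even.

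If $[t,\theta]$ is a unit, then so are the $\lambda_i$, since they and their inverses are integral. If $v([t,\theta])=2r>0$, then $P_i$ is a unit, so one of $P_i\pm s_i$ is a unit and $v(\lambda_i)=\pm2r$. In both cases $v(W)\in4\Z$. By \eqref{key}, the sum $v(W-1)+v(W-W_0)$ is even. If $v(W)\ge0$, one of its terms is $0$, and otherwise both equal $v(W)$. So both terms are even.

For (c), fix $v_0$ over $p$. The hypothesis on $p$ says that $v_0(j^2-4\rho^2)>v_0(\rho^2)$. Hence one of $j\pm2\rho$ has valuation $v_0(\rho)$ and the other has larger valuation. Choose the sign of $\rho$ so that $v_0(W_0)>0$. Changing the signs of both $s_i$ replaces $W$ by $W_0/W$, so we can also arrange that $v_0(W)>0$. The proofs of (a) and (b) are valid for every choice of signs.

Finally, $W$ determines $X$ by \eqref{key}, up to the choice of the sign of $\rho$. As a function of $(t,s_1s_2)$ on the irreducible curve $(s_1s_2)^2=UV$, the quantity $X$ has a pole above $t=\theta$. It is therefore nonconstant, and its fibres are finite and computable.
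\end{proof}

\begin{Remark}
The quantity $X$ is an $x$-coordinate on the genus one curve $(s_1s_2)^2=UV$, with origin at a point above $\theta$, and $W$ is obtained from it by pulling back along a $2$-isogeny. This is the mechanism of \cite{BT} for raising ramification indices. The condition on the gaps places the point on the non-identity component of the real locus, and this is what keeps all later square roots real.
\end{Remark}

\section{Galois representations of surfaces with real multiplication}

Fix $F$, $S$ and $\pp$ as in Theorem~\ref{shaf}, and let $\mathcal A$ be the set of surfaces described there. Let $\ell$ be a prime that splits in $\Z[\sqrt2]$, and fix a prime $\lambda$ above it. The $\lambda$-adic Tate module of $A\in\mathcal A$ gives a representation $\rho_A\colon G_F\to\GL_2(\Z_\ell)$. Its determinant is the cyclotomic character $\chi$. At a good prime $w\nmid\ell$, the trace of Frobenius lies in $\Z[\sqrt2]$, and both of its conjugates are at most $2\sqrt{Nw}$ in absolute value \cite{Rib}.

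The next argument goes back to Serre and Momose; compare \cite{FS,Alp}.

\begin{Lemma}\label{irred}
One can compute a prime $\ell\ge7$, split in $\Z[\sqrt2]$, unramified in $F$ and not below $S$, such that $\rho_A\bmod\ell$ is absolutely irreducible on $G_{F(\zeta_\ell)}$ for every $A\in\mathcal A$.
\end{Lemma}

\begin{proof}
We may replace $F$ by its Galois closure. Choose a rational prime $r$ that splits completely in $F$ and is not below $S$, a prime $\mathfrak r\mid r$, and a generator $\pi$ of some power $\mathfrak r^n$. Consider the algebraic integers
\begin{equation}\label{diff}
 \alpha^{120n}-\prod_{\sigma\in\Sigma}\sigma(\pi)^{120}\,,
\end{equation}
where $\alpha$ is a Weil $r$-number of degree at most $4$ and $\Sigma\subset\Gal(F/\Q)$. They form a finite computable set. None of them is zero. Otherwise the product would be real, of absolute value $r^{60n}$, whereas its valuation at a prime above $r$ is $0$ or $120n$. Choose $\ell>r$ with the stated splitting and ramification properties, dividing none of the norms of the numbers \eqref{diff}.

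Suppose that $\bar\rho=\rho_A\bmod\ell$ is not absolutely irreducible. It is odd, so it has a stable line over $\F_\ell$, with character $\psi$ say. At a prime not dividing $\ell$, the eigenvalues of inertia on the Tate module are roots of unity of degree at most $4$, so $\psi^{120}$ is unramified there. At a prime dividing $\ell$, the restriction of $\psi$ to inertia is $1$ or $\chi$, by Raynaud \cite{Ray}. Class field theory now shows that $\psi(\Frob_{\mathfrak r})^{120n}$ is congruent to $\prod_{\sigma\in\Sigma}\sigma(\pi)^{120}$, for some $\Sigma$, modulo a prime above $\ell$. Since $\psi(\Frob_{\mathfrak r})$ is the reduction of a Frobenius eigenvalue of $A$, this contradicts the choice of $\ell$.

Suppose next that $\bar\rho$ becomes reducible over $\overline{\F}_\ell$ on $G_{F(\zeta_\ell)}$. As $F(\zeta_\ell)/F$ is cyclic, $\bar\rho$ is then induced from its quadratic subextension, which is ramified at the primes above $\ell$. The image of $\bar\rho$ has order prime to $\ell$, so the image of inertia at such a prime is cyclic. A generator has trace zero, and hence has projective order $2$. By \cite{Ray}, however, inertia acts through $1$ and $\chi$, or through the two fundamental characters of level two. Its projective image thus has order $\ell-1$ or $\ell+1$, a contradiction.
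\end{proof}

Fix such an $\ell$, and put $q=N\pp$. Call a continuous representation $\rho$ of $G_F$ into $\GL_2(\Z/\ell^N)$ or $\GL_2(\Z_\ell)$ \textsf{admissible} if
\begin{enumerate}
\item[(i)] it is unramified outside $S$ and $\ell$, and has determinant $\chi$;
\item[(ii)] its reduction modulo $\ell$ is absolutely irreducible on $G_{F(\zeta_\ell)}$;
\item[(iii)] at each prime above $\ell$, its reductions modulo powers of $\ell$ extend to finite flat group schemes;
\item[(iv)] $\Tr\rho(\phi^2)=1+q^2$ for every lift $\phi$ of the arithmetic Frobenius at $\pp$.
\end{enumerate}

For $A\in\mathcal A$ the representation $\rho_A$ is admissible. Only (iv) needs comment. The character group of the toric part of the potential reduction at $\pp$ is a nonzero $\Z[\sqrt2]$-module, so it has rank one over that ring. The same is then true of the period lattice. Galois acts on both through the roots of unity $\pm1$. Hence $\rho_A(\phi)$ has eigenvalues $\pm1$ and $\pm q$.

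By a \textsf{model} we mean a tuple $M=(F',B,E,\mu)$. Here $F'/F$ is a finite extension, $B/F'$ is an abelian variety, $E\subset\End_{F'}(B)\otimes\Q$ is a field of degree $\dim B$, and $\mu\colon E\to\Qbar_\ell$ is an embedding. The $\mu$-part of the Tate module of $B$ is a semisimple two-dimensional representation $\rho_M$ of $G_{F'}$.

\begin{Proposition}\label{modular}
If $\rho\colon G_F\to\GL_2(\Z_\ell)$ is admissible, there is a model $M$ with $\rho|_{G_{F'}}\otimes\Qbar_\ell\simeq\rho_M$.
\end{Proposition}

\begin{proof}
By (iii) and \cite[Proposition 2.3.1]{Ray}, at each prime above $\ell$ the representation $\rho$ comes from an $\ell$-divisible group. It is therefore crystalline, and its determinant forces its Hodge--Tate weights to be $0$ and $1$. Since $\ell$ is unramified in $F$, it is potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}.

We now apply \cite[Theorem C]{BLGGT}. In dimension two and for $\ell\ge7$, it says the following. Suppose a representation of the Galois group of a totally real field is totally odd, finitely ramified, potentially diagonalizable with distinct Hodge--Tate weights, and residually absolutely irreducible over the $\ell$-th cyclotomic extension. Then it becomes automorphic over a finite totally real Galois extension. We obtain such an extension $F'$, and a cuspidal Hilbert eigenform $\Pi$ of parallel weight two over $F'$ whose Galois representation is $\rho|_{G_{F'}}$.

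Let $\qq$ be a prime of $F'$ above $\pp$. By (i) and (iv), some element of the Weil group at $\qq$ has eigenvalues $1$ and $q^{2m}$ with $m\ge1$. The representation $\Pi_\qq$ is tempered and satisfies local--global compatibility \cite{Car,Tay,Bla}. If it were a principal series or supercuspidal, the two eigenvalues would have the same absolute value. So $\Pi_\qq$ is a twist of the Steinberg representation.

By Jacquet--Langlands, $\Pi$ transfers to the quaternion algebra over $F'$ that is ramified at all but one real place, and also at $\qq$ if $[F':\Q]$ is even. By \cite{Car}, its Galois representation is cut out by the Hecke algebra from the Jacobian of an associated Shimura curve; see also \cite[\S3.2]{YZZ}. Enlarging $F'$ if necessary, we obtain the model.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{shaf}]
We first attach a finite test to each model $M=(F',B,E,\mu)$. Let $S'$ consist of the primes of $F'$ above $S$ or $\ell$ and the bad primes of $B$. Faltings' lemma \cite{Fal,Del} gives a computable finite set $T_M$ of primes outside $S'$ with the following property. Two semisimple two-dimensional representations of $G_{F'}$ over the closure of $\mu(E)$, unramified outside $S'$, are isomorphic if their Frobenius traces agree on $T_M$.

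By the Weil bounds, the traces at primes of $T_M$ of $\rho_M$, and of all $\rho_A$ with $A\in\mathcal A$, lie in a finite computable set of algebraic numbers. So we can compute $n_M$ such that two of these numbers are equal whenever they are congruent modulo $\ell^{n_M}$. Say that a representation of $G_F$ modulo $\ell^N$ \textsf{matches} $M$ if $N\ge n_M$ and its traces at the primes of $T_M$ are congruent to those of $\rho_M$ modulo $\ell^{n_M}$.

Suppose that $\rho_A\bmod\ell^N$ matches $M$. Then $\rho_A$ and $\rho_M$ are isomorphic on $G_{F'}$, and Faltings' isogeny theorem gives $\Hom_{F'}(A,B)\ne0$. Since $\Q(\sqrt2)$ acts on $A$, the surface $A_{F'}$ is either simple or isogenous to the square of an elliptic curve. So $B^2$ is isogenous to $A\times A'$ for some $A'$. By the isogeny theorem of Masser and W\"ustholz, in the explicit form of \cite[Th\'eor\`eme 1.4]{GR}, the degree of some such isogeny is bounded in terms of $[F':\Q]$, $\dim B$ and the height of $B$. This bounds the height of $A\times A'$. Bost's lower bound for the height of $A'$ \cite[Appendix]{GR2} then gives a computable upper bound for the height of $A$ that depends only on $M$.

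Models can be listed as $M_1,M_2,\dots$, by enumerating equations for abelian varieties and their endomorphisms. For each $N$, the set of admissible representations modulo $\ell^N$ is finite and computable, by Hermite's theorem. Condition (iii) is decidable here, because a finite flat model corresponds to an order of bounded discriminant in a given \'etale algebra.

Let $R_N$ be the set of admissible representations modulo $\ell^N$ that match none of $M_1,\dots,M_N$. Compute $R_1,R_2,\dots$ until one of them is empty. If $R_N$ is empty, then every $\rho_A\bmod\ell^N$ matches one of $M_1,\dots,M_N$, and we have the required bound.

It remains to show that the search stops. Reduction modulo $\ell^N$ maps $R_{N+1}$ to $R_N$. If all these finite sets were nonempty, their inverse limit would contain an admissible representation $\rho$ over $\Z_\ell$. By Proposition~\ref{modular}, its restriction to some $G_{F'}$ is $\rho_{M_i}$ for some $i$. Then $\rho\bmod\ell^N$ matches $M_i$ for all large $N$, a contradiction.
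\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
The finitely many $t\in\PP^1(\Q)$ with $f(t)=0$ or $U=V$ can be tested directly. Let $t$ be any other point of the gap for which $f(t)$ is a square. Lemmas~\ref{lift} and~\ref{surface} give an element $W$, a totally real field $F$, and a curve $H/F$ with Jacobian $J$. The field $F$ has bounded degree and is unramified outside $S$, so it belongs to a finite computable list.

For each field on the list, enlarge the set of primes above $S$ to a finite set $S_F$ such that the ring of $S_F$-integers is principal. For each $v\notin S_F$, the twist of $J$ by $d$ has good reduction at $v$ when $v(d)$ has the right parity, and for almost all $v$ the right parity is even. We can choose $d\in F^\times$ with all these parities. The twist of $J$ by $d$ then satisfies the hypotheses of Theorem~\ref{shaf} for $F$, $S_F$ and some $\pp\in S_F$.

We thus have a computable bound, independent of $t$, for the stable Faltings height of $J$. By the explicit comparison with the theta height \cite{Paz} and Northcott's theorem, the $\Qbar$-isomorphism class of $H$ lies in a finite computable set. The invariant $\nu$ is unchanged by coordinate changes, so Lemma~\ref{surface}(4) places $W$ in a finite computable set. By Lemma~\ref{lift}, the same is true of $t$. Testing these candidates completes the computation.
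\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The points with $y=0$ are found directly. By (1), any other rational point lies over one of the three components of the complement of the arcs $I(Q_i)$. Such a component is a gap for one pair $Q_i,Q_j$. Both roots of the third form lie in the other gap of that pair. Take $\theta$ to be one of these roots and apply Theorem~\ref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{genus2}]
Let $Q_i$ be an integral form with roots $a_{2i-1},a_{2i}$ that is negative on the arc $(a_{2i-1},a_{2i})$. Then condition (1) of Theorem~\ref{main} holds. By \eqref{cross}, a prime divides the numerator of $\nu(Q_i,Q_j)$ if and only if it divides the numerator of the corresponding cross-ratio. So condition (2) is the stated hypothesis.

For the density assertions, fix an ordered pair of the quadratic factors. In the split case, fix any two disjoint pairs of linear factors and take their products. Condition (2) holds for this pair if some odd prime $p$ divides the discriminant of the first form but not the resultant. In either family this is a congruence condition modulo $p$, of density $1/p+O(1/p^2)$. The conditions at finitely many primes are independent, also within the open cone defined by disjointness of the arcs. Since $\sum1/p$ diverges, the set where all of them fail has density zero. There are only finitely many pairs to consider, and the result follows.
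\end{proof}

\end{document}
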